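\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\mathbf e_3}
\newcommand{\cV}{\mathcal V}
\newcommand{\cR}{\mathcal R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\la}{\lambda}
\newcommand{\ve}{\varepsilon}
\newcommand{\pp}{\partial}
\newcommand{\zb}{\bar z}

\title[Finite-time bubble towers]{Finite-time bubble towers for the two-dimensional harmonic map flow into $S^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that any number of bubbles can form at one point, in finite time, under the harmonic map flow from a surface into $S^2$. On every compact surface, for arbitrary smooth boundary values, interior points $q_1,\dots,q_k$ and positive integers $m_1,\dots,m_k$, there is a solution that develops a tower of exactly $m_i$ bubbles at $q_i$ at its first singular time. All scales are determined asymptotically, and the limit map can be taken arbitrarily close to a given map. At the points with $m_i=1$, every quantized rate $(T-t)^L|\log(T-t)|^{-2L/(2L-1)}$, $L\ge1$, can be prescribed.
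\end{abstract}

\maketitle

\section{Introduction and main result}

Throughout, $M$ is a compact Riemannian surface whose boundary is smooth and possibly empty. We study maps $u:M\times[0,T)\to S^2$ that solve
\begin{equation}\label{flow}
u_t=\Delta u+|\nabla u|^2u,\qquad u(\cdot,0)=u_0,\qquad u|_{\pp M}=u_0|_{\pp M}.
\end{equation}
By the work of Struwe \cite{St} and Chang \cite{Ch}, the classical solution exists until energy concentrates at finitely many points $q_i$. Suppose this happens at a finite time $T$ and at interior points. The energy identity \cite{Q,DT} then gives
\begin{equation}\label{defect}
|\nabla u(\cdot,t)|^2\rightharpoonup|\nabla u_*|^2+8\pi\sum_{i=1}^k m_i\,\delta_{q_i}\qquad\text{as }t\uparrow T .
\end{equation}
Here $u_*$ is the weak limit of $u(\cdot,t)$, and $m_i\ge1$ is the total unsigned degree of the harmonic spheres that split off at $q_i$. See \cite{JLS} for the decomposition in continuous time. The constant $8\pi$ is $\int|\nabla W|^2$ for the degree one harmonic map
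\[
W(y)=\frac{(2y,\ |y|^2-1)}{1+|y|^2},\qquad W(\infty)=\e=(0,0,1).
\]

The first finite-time singularities were found by Chang, Ding and Ye \cite{CDY} in the $1$-corotational class. In that class, the rates
\begin{equation}\label{quant}
\la(t)\sim (T-t)^L\,|\log(T-t)|^{-\frac{2L}{2L-1}},\qquad L=1,2,\dots,
\end{equation}
were predicted by van den Berg, Hulshof and King \cite{BHK} and realized by Rapha\"el and Schweyer \cite{RS1,RS2}. Symmetry was removed by D\'avila, del Pino and Wei \cite{DPW}. For a planar domain and nearly constant boundary values, they produce one bubble with rate $L=1$ at each of $k$ prescribed distinct points.

All these examples have $m_i=1$, and in symmetric classes nothing else can happen. For $1$-corotational maps, bubble trees are excluded by van der Hout \cite{vdH} and T. Kim \cite{K}. For higher equivariance degree on the disk, Samuelian \cite{Sa} excludes finite-time blow-up altogether. Topping's bubble tree \cite{T2} forms in infinite time and has a different target. Finite-time trees are known for wave maps; see \cite{KP} and the references there. To our knowledge, none was known for \eqref{flow}. We show that every choice of the $m_i$ occurs.

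\begin{theorem}\label{main}
For each $m\ge1$ there is an integer $L(m)$, with $L(1)=1$, such that the following holds. Let $u^\circ:M\to S^2$ be smooth, let $q_1,\dots,q_k$ be distinct interior points, and let $\delta>0$. For each $i$ choose integers $m_i\ge1$ and $L_i\ge L(m_i)$, a number $\kappa_i>0$, and $O_i\in O(3)$ with $O_i\e=u^\circ(q_i)$.

Then for every sufficiently small $T>0$ there is a smooth $u_0$, equal to $u^\circ$ outside the $\delta$-neighborhood of the points $q_i$, whose flow is classical on $[0,T)$ and blows up at time $T$ exactly at these points. Moreover
\begin{equation}\label{decomp}
u(x,t)-u_*(x)-\sum_{i=1}^k\sum_{j=1}^{m_i}O_{ij}\Big[W\Big(\frac{x-q_i}{\la_{ij}(t)}\Big)-\e\Big]\to0
\end{equation}
in $H^1\cap L^\infty$ as $t\uparrow T$, where
\[
\la_{ij}(t)=\kappa_{ij}\,\frac{(T-t)^{L_i+2(j-1)}}{|\log(T-t)|^{\frac{2L_i}{2L_i-1}+j-1}} .
\]
The constants satisfy $\kappa_{ij}>0$, $\kappa_{i1}=\kappa_i$, $O_{ij}\in O(3)$, $O_{i1}=O_i$, $\det O_{ij}=\det O_i$ and $O_{ij}\e=(-1)^{j-1}u^\circ(q_i)$. The map $u_*$ is Lipschitz and $\|u_*-u^\circ\|_{H^1\cap L^\infty}<\delta$.
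\end{theorem}

On a curved surface, $x-q_i$ stands for the isothermal coordinate of \S\ref{s2}, and the bracket is multiplied by a fixed cut-off equal to $1$ near $q_i$.

\begin{corollary}
For any $M$ and any smooth boundary values that extend to $M$, the measures that arise as interior energy defects at a finite first singular time are exactly the measures $8\pi\sum_{i=1}^k m_i\delta_{q_i}$ with $k\ge1$ and positive integers $m_i$.
\end{corollary}

Theorem 1 of \cite{DPW} is the case of a planar domain with $u^\circ\equiv\e$ and $m_i=L_i=1$. Taking $m_i=1$ and arbitrary $L_i$ gives all the rates \eqref{quant} without symmetry, chosen independently at different points. The theorem also shows that the single-bubble hypothesis in \cite{RWW} is not automatic, even for the target $S^2$.

Two questions are left open. For $m\ge2$ our $L(m)$ is large, and we do not know whether $L(m)=1$ is possible. We also do not decide whether a single bubble of degree at least two, or bubbles of opposite orientations at one point, can appear in finite time.

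The mechanism is as follows. Consecutive bubbles in a corotational tower have opposite orientations and interact strongly. Ours have the same orientation, so the tower is a rational map and has no interaction energy. Each bubble is driven only by the motion of the previous one, provided that one is slightly off center. A background term $\zb^2$ pushes the outermost bubble off center, and the effect propagates down the tower.

The proof keeps the inner--outer point of view of \cite{DPW}, but it uses no linear theory for the inner problem. In its place we use the favorable sign in the Bochner formula for $\bar\pp u$. The use of $\bar\pp u$ for this flow goes back to Topping \cite{T1}. The formula appears in Liu--Yang \cite{LY} and Song--Waldron \cite{SW}, and \cite{SW,HLS} use it to bound the blow-up scale from above. Slow motion in the $L^2$ metric on rational maps is an idea from soliton dynamics \cite{Wa}. Selecting finitely many modes by Brouwer's theorem is standard, as in \cite{MZ,RS2}.

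Sections \ref{s2} and \ref{s3} describe the towers. Section \ref{s4} states the a priori estimate, which is proved in \S\S\ref{s5}--\ref{s7}. The theorem follows in \S\ref{s8}.

\section{The complex form of the flow and the tower ansatz}\label{s2}

Until \S\ref{s8} the estimates are local and are made at each $q_i$ separately. We drop the index $i$ and, after applying $O_i^{-1}$, assume that $O_i=I$.

\subsection{The equation for $\bar\pp u$}
Choose an isothermal coordinate $z$ centered at $q$ in which the metric is $a^{-1}|dz|^2$, with $a=1+O(r^2)$ and $r=|z|$. From now on $\Delta=4\pp_z\pp_{\zb}$. Write
\[
u=\Sigma(w)=\frac{(2\bar w,\,1-|w|^2)}{1+|w|^2},\qquad\text{so that }\ \Sigma(\la/z)=W(z/\la).
\]
Vector fields along $u$ are written as complex functions, with
\[
(X,X')_w=\frac{X\overline{X'}}{(1+|w|^2)^2},\qquad D_\bullet X=\pp_\bullet X-\frac{2\bar w\,\pp_\bullet w}{1+|w|^2}X .
\]
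These objects are intrinsic and extend across the poles of $w$. With $\psi=w_{\zb}$, equation \eqref{flow} becomes
\begin{equation}\label{cx}
w_t=4aD_z\psi,\qquad\text{and hence}\qquad \cL\psi:=D_t\psi-4D_{\zb}(aD_z\psi)=0 .
\end{equation}
The connection $(D_t,D_z,D_{\zb}+a_{\zb}/a)$ is compatible with the norm $\|\varphi\|=a^{1/2}|\varphi|_w$, and $[D_{\zb},D_z]=-2(|w_z|_w^2-|w_{\zb}|_w^2)$. Kato's inequality therefore gives, wherever $\varphi\ne0$,
\begin{equation}\label{kato}
(\pp_t-a\Delta+aJ)\|\varphi\|\le\|\cL\varphi\|,\qquad J=4|w_z|_w^2-4|\psi|_w^2+2(\log a)_{z\zb}.
\end{equation}

\subsection{Choice of constants}
Put
\begin{gather*}
\tau=T-t,\qquad s=|\log\tau|,\qquad \sigma=(r^2+\tau)^{1/2},\qquad n=2L-1,\\
\la=\kappa\tau^Ls^{-1-1/n},\qquad A=\la s/\tau .
\end{gather*}
Let $N$ be a large integer depending only on $m$, and set
\[
\begin{array}{llll}
\beta=0,&\eta=\tau^{1/(4N)},&\vartheta=1&\text{if }m=1,\\[2pt]
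\beta=-\frac18,&\eta=\tau^2/s,&\vartheta=\tau&\text{if }m\ge2 .
\end{array}
\]
For $m\ge2$ we take $L(m)=4N+1$. Define $\la_j=\la\eta^{j-1}$, $\rho=\la_0=\la/\eta$ and $\ve=\eta^N$. In both cases
\begin{equation}\label{small}
A\sqrt\tau+\rho^2/\tau\lesssim\ve^2,\qquad A\lesssim\rho/\tau,\qquad \log(1/\eta)\approx s .
\end{equation}

Implicit constants are independent of $T$, which is chosen last, and $o(1)$ refers to $T\to0$. We write $X\preceq Y$, or $X=O_*(Y)$, if $|X|\lesssim\eta^{-C}Y$ with an exponent $C$ that depends \emph{only on $m$}. The integer $N$ is chosen large compared with the finitely many such exponents below.

Fix a smooth cut-off $\chi_1(r)$ equal to $1$ for $r\le1$ and to $0$ for $r\ge2$. Let $\chi_c=\chi_1(r/c)$ and $\chi=\chi_\rho$.

For $m=1$ let $\alpha_1=1$ and $\gamma_1=0$. For $m\ge2$ put $l_j=L+2(j-1)$, $\alpha_1=1$, $\gamma_1=1/(L+1)$, $\Omega_1=0$, and
\begin{equation}\label{consts}
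\Omega_{j+1}=\Omega_j-\gamma_j,\qquad \gamma_{j+1}=\frac{\Omega_{j+1}}{l_{j+1}+1},\qquad
\alpha_{j+1}=\frac{\alpha_j\gamma_j(2\Omega_{j+1}-l_j\gamma_j)}{8l_{j+1}} .
\end{equation}
Then $\Omega_2=-\gamma_1$, and $\Omega_{j+1}=l_j\gamma_j$ for $j\ge2$. Hence all the $\alpha_j$ are nonzero.

\subsection{The tower}
We call $\theta=(p_j,d_j)_{j=1}^m\in\C^{2m}$ \emph{admissible} if
\[
|p_j/\la_j-\alpha_j|+|d_j/\vartheta-\gamma_j|\le10s^{-1/2}\quad\text{for all }j .
\]
The \emph{normalized parameters} are $p_j/\la_j$ and $d_j/\vartheta$. Define a continued fraction $h=h_1$ by $h_{m+1}=0$ and
\[
\frac1{h_j}=V_j=x_j-\cR_j(h_{j+1}),\qquad x_j=\frac z{p_j},\qquad \cR_j(w)=\frac{w+d_j}{1-\bar d_jw}.
\]
Each $\cR_j$ is a rotation of the sphere. For a fixed large $K$, downward induction gives
\begin{equation}\label{tails}
\begin{aligned}
h_j&=\frac{p_j}z\big(1+O(\la_j/r)\big)&&\text{for }r\ge K\la_j,\\
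V_j&=x_j-d_j+O(\la_{j+1}/r)&&\text{for }r\ge K\la_{j+1}.
\end{aligned}
\end{equation}

At fixed $z$, the M\"obius map $h_{k+1}\mapsto h_k$ has spherical derivative
\[
\frac{1+|\cR_k(h_{k+1})|^2}{1+|x_k-\cR_k(h_{k+1})|^2}.
\]
This is $1+O(r/\la_k)$ for $r\le K\la_k$, and it is always comparable to $(1+r/\la_k)^{-2}$. Let $\Lambda_j$ be the product of these derivatives over $k<j$. With $\phi(x)=(1+|x|^2)^{-2}$, we obtain
\begin{equation}\label{weight}
\frac{\chi\Lambda_j^2}{(1+|V_j|^2)^2}=\phi(x_j-d_j)\Big(1+O\Big(\min\big(1,\tfrac r{\la_{j-1}}\big)+\min\big(1,\tfrac{\la_{j+1}}r\big)\Big)\Big).
\end{equation}

We also need homogeneous coordinates. Write $h_j=P_j/Q_j$, with $(Q_{m+1},P_{m+1})=(1,0)$ and
\[
P_j=Q_{j+1}-\bar d_jP_{j+1},\qquad Q_j=x_jP_j-P_{j+1}-d_jQ_{j+1}.
\]
Then $\deg P_j=m-j$ and $\deg Q_j=m-j+1$. Let
\[
\Phi=(Q,P)=(Q_1,P_1),\qquad \Xi=(-\bar P,\bar Q)/|\Phi|^2,\qquad\text{so that }\det(\Phi,\Xi)=1 .
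\]
The recursion gives $|\Phi|^2\approx\prod_j(1+r/\la_j)^2\ge1$. In particular $h$ has degree $m$. On $B_{3\rho}$, the vectors $\Phi$ and $\Xi$ and their derivatives up to order three, in $z/\rho$ and in the normalized parameters, are $O_*(1)$.

\section{The $L^2$ metric along the tower}\label{s3}

For vector fields along $h$ let
\[
\langle X,X'\rangle=\frac1\pi\int_\C\frac{X\overline{X'}}{(1+|h|^2)^2}\,\chi .
\]
We say that a variation of $h$ is \emph{read at level $j$} when it is represented by the variation of $V_j$ that produces it. Read at level $j$, the weight in $\langle\cdot,\cdot\rangle$ is \eqref{weight}.

Let $X_j=\pp_{p_j}h$ and $Y_j$ be the variations that equal $-z/p_j^2$ and $-1/p_j$ at level $j$. Then $Q^2X_j$ and $Q^2Y_j$ are nonzero multiples of $zP_j^2$ and $P_j^2$. They therefore form a basis of the space $\mathcal P$ of polynomials of degree at most $2m-1$. They are $O_*(1/\rho)$ in the norm $\|S\|_\infty=\sup_{B_\rho}|S|$.

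For any velocity $\dot\theta$, write $\dot h=\sum_j(\dot p_jX_j+E_j)$, where $E_j$ is caused by $\dot d_j$. The spherical lengths satisfy
\begin{equation}\label{sizes}
|X_j|_h\lesssim\frac{\Lambda_j\,r}{(r+\la_j)^2},\qquad |Y_j|_h\lesssim\frac{\Lambda_j\la_j}{(r+\la_j)^2},\qquad |E_j|_h\lesssim\Lambda_{j+1}|\dot d_j| .
\end{equation}
Put
\[
\cV=\tau\max_j\Big(\frac{|\dot p_j|}{\la_j}+\frac{|\dot d_j|}{\vartheta}\Big),\qquad \omega_1=0,\qquad\omega_{j+1}=\dot d_j+\bar\omega_j .
\]

\begin{lemma}\label{metric}
For admissible $\theta$ and every $\dot\theta$,
\begin{align*}
\langle\dot h,X_1\rangle&=2\log(1/\eta)\,\dot p_1+O(\cV\la/\tau),\\
\langle\dot h,Y_j\rangle&=d_j\dot p_j+p_j\omega_{j+1}+O\big(\cV\la_j\vartheta/(\tau s)\big),\\
\langle\dot h,X_{j+1}\rangle&=2\log(1/\eta)\,\dot p_{j+1}+\tfrac12d_j^2\dot p_j+p_jd_j\omega_{j+1}+O(\cV\la_{j+1}/\tau).
\end{align*}
Consequently
\begin{equation}\label{coerc}
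\cV\lesssim\max_j\frac\tau{\la_j}\Big(\frac{|\langle\dot h,X_j\rangle|}{s}+\frac{|\langle\dot h,Y_j\rangle|}{\vartheta}\Big).
\end{equation}
\end{lemma}

\begin{proof}
Let $I[g]=\frac1\pi\int g(x)\phi(x-d)\,dx$. Then $I[1]=1$ and $I[x]=d$. Expanding $\phi(x-d)$ in $d$ and integrating in the angle gives
\begin{equation}\label{model}
\begin{gathered}
I[1/\bar x]=d+O(|d|^2),\qquad I[x/\bar x]=\tfrac12d^2+O(|d|^3),\\
|I[x^2/\bar x]|+|I[x/\bar x^2]|\lesssim|d|^2 .
\end{gathered}
\end{equation}
From \eqref{weight} and \eqref{sizes},
\[
\langle X_j,X_j\rangle=2\log(1/\eta)+O(1),\qquad \langle Y_j,Y_j\rangle=O(1),\qquad\langle X_j,Y_j\rangle=d_j+O(\eta s).
\]
If $m=1$, then also $E_1=p_1\dot d_1Y_1$, $\langle Y_1,Y_1\rangle=1+O(\eta)$, and the three formulas follow. Assume from now on that $m\ge2$. Then $|d_j|\lesssim\tau$ and $|\dot d_j|\le\cV$.

\emph{Step 1: the terms $\dot p_kX_k$.} At level $j$ and for $r\ge K\la_{j+1}$, \eqref{tails} gives
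\begin{equation}\label{next}
(X_{j+1},Y_{j+1})=-(1+|d_j|^2)\Big(\frac1z,\frac{p_{j+1}}{z^2}\Big)\big(1+O(\la_{j+1}/r)\big).
\end{equation}
We use \eqref{sizes} for $r\le K\la_{j+1}$, and \eqref{weight}, \eqref{model}, \eqref{next} elsewhere. This gives
\[
\langle X_j,X_{j+1}\rangle=\tfrac12d_j^2+O(\eta),\qquad \langle X_j,Y_{j+1}\rangle=O(\eta\tau^2).
\]

Next, $\langle X_{j-1},X_{j+1}\rangle=O(\eta^2)$. Outside the annulus $K\la_j\le r\le\la_{j-1}$ this follows from \eqref{sizes}. Inside it, the integrand read at level $j-1$ is
\[
c\,z\,\zb^{-3}\big(1+O(\la_j/r+r/\la_{j-1})\big),\qquad |c|\lesssim\eta^2,
\]
with $c$ constant, and the leading term has zero angular mean.

For $k\le j-2$, the bound $|X_k|_h\lesssim r/\la_k^2$ gives
\[
|\langle X_k,X_{j+1}\rangle|\lesssim s\la_j^2/\la_k^2,\qquad |\langle X_k,Y_j\rangle|\lesssim\la_j\la_{j-1}/\la_k^2 .
\]
When $k$ exceeds the index of the test field, the product is $O(s)$ by Cauchy--Schwarz. Multiplying these estimates by $|\dot p_k|\le\cV\la_k/\tau$ gives the $\dot p$-terms of the lemma, with errors as stated.

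\emph{Step 2: the terms $E_k$.} By \eqref{sizes}, $|\langle E_k,X_j\rangle|\lesssim\cV\la_j$ for $k\ge j$, and $|\langle E_k,Y_j\rangle|\lesssim\cV\eta\la_j$ for $k>j$. It remains to test $E^j=E_1+\dots+E_j$ against $X_{j+1}$ and $Y_j$.

The field $E_k$ is produced by the variation $\dot\cR_k/\cR_k'$ of $h_{k+1}$. This is the Killing field
\[
(1+|d_k|^2)^{-1}\big(\dot d_k+(d_k\dot{\bar d}_k-\bar d_k\dot d_k)w+\dot{\bar d}_kw^2\big)\quad\text{at }w=h_{k+1}.
\]
For $k<j$ and $r\le\la_{j-1}$, the map $h_{k+1}\mapsto h_k$ is within $O(r/\la_{j-1})$ of a rotation independent of $z$. That rotation is within $O(\tau)$ of $w\mapsto-1/w$, which exchanges the fields $\omega+\bar\omega w^2$ and $\bar\omega+\omega w^2$.

Hence $E^{j-1}$ is produced by the variation $\omega_j+\bar\omega_jh_j^2$ of $h_j$, up to two errors. One is a Killing field of size $O(\cV\tau)$ independent of $z$, and the other has length $O(\cV r/\la_{j-1})$. Also $E_j=-\dot d_j+O(\cV\la_{j+1}/r)$ at level $j$. So at level $j$, for $K\la_{j+1}\le r\le\la_{j-1}$,
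\begin{equation}\label{rot}
E^j=-(\xi_0+\xi_1x_j+\xi_2x_j^2)+O\Big(\cV\Big(\frac r{\la_{j-1}}+\frac{\la_{j+1}}r\Big)(1+|x_j|^2)\Big),
\end{equation}
with constants $\xi_0=\omega_{j+1}+O(\cV\tau)$, $\xi_1=O(\cV\tau)$ and $\xi_2=O(\cV)$.

Test \eqref{rot} against \eqref{next}. The error terms and the two omitted regions contribute $O(\cV s\la_{j+1})$. By \eqref{model},
\[
\langle E^j,X_{j+1}\rangle=p_jd_j\omega_{j+1}+O(\cV s\la_{j+1}).
\]

For $\langle E^j,Y_j\rangle$, split the integral at $r=\la_j\eta^{-1/2}$. On the inner part use \eqref{rot} and $\phi(x-d_j)=\phi(x)(1+O(\tau))$. The result is $p_j\omega_{j+1}+O(\cV\tau s\la_j)$.

On the outer part, $E_j$ contributes $O(\cV\eta\la_j)$. If $j\ge2$, read $E^{j-1}$ and $Y_j$ at level $j-1$, using \eqref{rot} and \eqref{next}. The leading integrand is a combination of the functions $x^i\bar x^{-2}\phi(x)$, $i=0,1,2$, all of zero angular mean. What remains is $O(\cV\tau s\la_j)$. This proves the three formulas.

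Finally, divide the formulas by $s\la_j/\tau$ and $\vartheta\la_j/\tau$ as in \eqref{coerc}. In the normalized unknowns, ordered as $\dot p_1,\dot d_1,\dot p_2,\dot d_2,\dots$, the system is triangular up to $O(\cV/s)$. Its coefficients are bounded and its diagonal is bounded away from zero. This gives \eqref{coerc}.
\end{proof}

\section{The inner--outer decomposition}\label{s4}

Fix a small $r_0>0$. Modify $u^\circ$ inside each $B_{5r_0}$ to a smooth map $u^\flat$ that equals $\Sigma(\beta\zb^2)$ on $B_{4r_0}$ and satisfies $\|u^\flat-u^\circ\|_{H^1\cap L^\infty}<\delta/2$. Let $R=c_0\sqrt\tau$, where the small constant $c_0$ is fixed in Lemma \ref{psi}.

\subsection{Inner variables}
Suppose that $u$ is uniformly close to $\Sigma(h)$ on $B_{3\rho}$. Then we can write $w=\tilde P/\tilde Q$, where
\[
\tilde\Phi=(\tilde Q,\tilde P)=\Phi+f\,\Xi,\qquad f=|\Phi|^2\zeta,\qquad\zeta=\frac{Qw-P}{\bar Q+\bar Pw}.
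\]
Here $|\zeta|=\tan\frac12\operatorname{dist}(u,\Sigma(h))$ and $|\tilde\Phi|^2=|\Phi|^2(1+|\zeta|^2)$. For any first order derivative $\pp$,
\begin{equation}\label{ric}
\tilde Q^2\pp w=\det(\tilde\Phi,\pp\tilde\Phi)=Q^2\pp h+\pp f+2f\det(\Xi,\pp\Phi)+f^2\det(\Xi,\pp\Xi).
\end{equation}
We determine $\theta(t)$ by the conditions
\begin{equation}\label{orth}
\int f\,\bar S\,|\Phi|^{-4}\chi=0\qquad\text{for all }S\in\mathcal P .
\end{equation}

At $\zeta=0$, the derivative of this integral in a direction $\dot\theta$ is $-\pi\langle\dot h,S/Q^2\rangle$. Take $S=(z/\rho)^i$, divide by $\rho^2$, and use normalized parameters. By \eqref{coerc} the derivative then has an inverse of size $O_*(1)$, and the second derivatives are $O_*(1)$.

For large $N$ the implicit function theorem therefore applies whenever $|\zeta|\le3\ve$. It gives a locally unique $\theta$, depending smoothly on $u$ and $t$. If $u$ is $O(\ve^2)$-close to the tower with parameters $\theta^\circ$, it gives a solution whose normalized parameters are within $O_*(\ve^2)$ of those of $\theta^\circ$.

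\subsection{Outer variables}
Let $v=w-\beta\zb^2$ and $\tilde v=\chi_{r_0}(1-\chi)v$, a function on $\C$. For $j+k\le n$ put
\[
b_{jk}(t)=\pp_z^j\pp_{\zb}^k\big(e^{\tau\Delta}\tilde v(t)\big)(0),\qquad H_{jk}=e^{-\tau\Delta}\frac{z^j\zb^k}{j!\,k!},\qquad \Pi=\sum b_{jk}H_{jk}.
\]
The $H_{jk}$ are caloric polynomials with $|H_{jk}|\lesssim\sigma^{j+k}$. We single out one term by writing
\[
\Pi=-bH+\Pi',\qquad H=\frac{(L-1)!}{(-4)^{L-1}}H_{L-1,L},\qquad b=-\frac{(-4)^{L-1}}{(L-1)!}\,b_{L-1,L}.
\]
Thus $H$ is $\zb$ times a polynomial in $r^2$ and $\tau$, and $H_{\zb}(0,t)=\tau^{L-1}$. Define
\[
b_*=\tfrac14Ln\kappa s^{-1/n},\qquad \ell=\frac{\log(r/\la)}{\log(\sqrt\tau/\la)},\qquad
\psi_0=(1-\chi_{K\la})\big(2\beta\zb-b\,\ell H_{\zb}\big).
\]

\subsection{The trapping region}
Let $\bZ(t)$ be the complex vector, with the maximum norm, whose components are
\begin{gather*}
s^{1/2}\Big(\frac{p_j}{\la_j}-\alpha_j\Big),\qquad s^{1/2}\Big(\frac{d_j}\vartheta-\gamma_j\Big),\qquad s^{1/2}\Big(\frac b{b_*}-1\Big),\\
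s^{3/4}A^{-1}\tau^{(j+k-1)/2}\,b_{jk}\qquad\text{for }(j,k)\ne(L-1,L).
\end{gather*}
With $\mu=\la/r+\sigma^n$, let
\[
\mathcal E(t)=\max\Big\{\sup_{B_{3\rho}}\frac{|\zeta|}\ve,\ \sup_{2\rho\le r\le r_0}\frac{|v-h|}\mu,\ \sup_{B_R}\frac{|\psi-\psi_0|_w}A\Big\}.
\]
When there are several points, $\bZ$ collects the components from all of them and $\mathcal E$ is the maximum over all of them. Put $\cM=\max(|\bZ|,\mathcal E)$.

\subsection{Initial data}
For $|\mathbf a|\le2$, let $\theta^\circ$, $b^\circ$, $b_{jk}^\circ$ be the values at $t=0$ that would give $\bZ=\mathbf a$. Let $h^\circ$ and $\Pi^\circ=-b^\circ H+\Pi'^\circ$ be the corresponding functions. Take $u_0=u^\flat$ outside the disks $B_{2r_0}$, and inside them take
\begin{equation}\label{data}
w(\cdot,0)=\beta\zb^2+\chi_{r_0}\big(h^\circ-(1-\chi_{K\la})\,\ell\,b^\circ H+\Pi'^\circ\big).
\end{equation}
This is a smooth map into the sphere, with energy bounded independently of $T$. Direct inspection gives, at $t=0$,
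\begin{equation}\label{data2}
|\tilde v|\lesssim\frac\la r+s^{-1/n}\sigma^n,\qquad |\tilde v-\Pi^\circ|\lesssim\frac\la r\Big(\frac\sigma{\sqrt T}\Big)^{n+2}.
\end{equation}
For the second bound we used $1-\ell=O(s^{-1}|\log(r/\sqrt T)|)$.

It follows that $b_{jk}(0)-b^\circ_{jk}=O(\la T^{-(1+j+k)/2})$. On $B_{3\rho}$ we have $|w-h^\circ|\lesssim\ve^2$ by \eqref{small}, and we define $\theta(0)$ as the solution of \eqref{orth} near $\theta^\circ$. Differentiating \eqref{data} in $\zb$, we conclude that
\begin{equation}\label{data3}
\bZ(0)=\mathbf a+o(1),\qquad\mathcal E(0)=o(1),\qquad|\psi-\psi_0|_w\lesssim As^{-3/4}\ \text{ on }B_R\times\{0\}.
\end{equation}

Away from the disks $B_{r_0/4}$, the data converge smoothly to $u^\flat$ as $T\to0$. We apply the local energy inequality and $\epsilon$-regularity \cite{St,Ch}. As long as the solution exists in $[0,T)$, they give
\begin{equation}\label{ext}
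u=u^\flat+o(1)\quad\text{in }C^1\Big(M\setminus\bigcup B_{r_0/2}\Big),
\end{equation}
with uniform bounds for the higher derivatives on $r_0/2\le r\le3r_0$.

\begin{prop}\label{apriori}
Let $T$ be small. If $\cM\le1$ on $[0,t^*]$ and $\bZ(t^*)=0$, then $\cM\le\frac12$ on $[0,t^*]$.
\end{prop}

In \S\S\ref{s5}--\ref{s7} we work on $[0,t^*]$ under these hypotheses.

\section{The outer problem}\label{s5}

Since $\mathcal E\le1$, we have $|v|\lesssim\mu$ and $w$ is small for $K\la\le r\le3r_0$. A solution with values in a small ball on a parabolic cylinder of radius $cr$ satisfies $|\nabla u|\lesssim1/r$ on the half cylinder. This is Bernstein's estimate, applied to $|\nabla u|/(u\cdot\e-\frac12)$. It holds down to $t=0$ because \eqref{data} obeys the same bound.

We may then regard
\[
v_t=a\Delta v-\frac{8a\bar w\,\psi}{1+|w|^2}\,v_z
\]
as a linear equation for $v$. After doubling $K$, Schauder estimates give
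\begin{equation}\label{der}
|v|+r|\nabla v|+r^2\big(|\nabla^2v|+|v_t|\big)\lesssim\mu\qquad\text{for }K\la\le r\le2r_0 .
\end{equation}
Combining this with $\mathcal E\le1$, we also have
\begin{equation}\label{crude}
\begin{gathered}
|\psi|_w\lesssim1\ \text{ on }B_{2r_0},\qquad |\psi|_w\lesssim\rho/\tau\ \text{ on }B_{3\rho},\\
|v_{\zb}|\lesssim A\ \text{ for }\rho\le r\le R .
\end{gathered}
\end{equation}

\begin{lemma}\label{outer}
Let $G_\tau=(4\pi\tau)^{-1}e^{-r^2/4\tau}$. Then
\begin{equation}\label{bjk}
\dot b_{jk}=-4\pi p_1\,\pp_z^{j+1}\pp_{\zb}^kG_\tau(0)+O\big(s^{-1}\la\tau^{-(3+j+k)/2}\big).
\end{equation}
The first term vanishes unless $k=j+1$, and
\begin{equation}\label{bdot}
\dot b=-\tfrac L4\,p_1\tau^{-L-1}+O(s^{-1}\la\tau^{-L-1}).
\end{equation}
Moreover
\begin{align}
|v|&\le o(1)\,\sigma^n&&\text{for }R/4\le r\le r_0,\label{far}\\
|v-\Pi|+\sqrt\tau\,|\nabla(v-\Pi)|&\lesssim\la/\sqrt\tau&&\text{for }r=R.\label{match}
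\end{align}
\end{lemma}

\begin{proof}
By \eqref{der} and \eqref{crude}, the function $\mathcal N=v_t-\Delta v$ satisfies $|\mathcal N|\lesssim\mu+\mu^2/r$. Let $F=\tilde v_t-\Delta\tilde v$. It is bounded for $r\ge r_0$, and for $r\le r_0$
\[
F=(1-\chi)\mathcal N-\chi_tv+4\chi_zv_{\zb}+4\pp_z(\chi_{\zb}v).
\]
Fix $c_1\ll c_0$ and write $F=F_1+\pp_zF_2+F_3$. Here $F_2=4\chi_{\zb}v$, and $F_1$ and $F_3$ are the parts of the remaining terms inside and outside $B_{c_1\sqrt\tau}$. Then
\begin{gather*}
\|F_1\|_{L^1}\lesssim\la+\rho A\lesssim\frac{\la}{s\sqrt\tau},\qquad |F_3|\lesssim\sigma^n,\\
\|F_2\|_{L^1}\lesssim\la,\qquad\int F_2=-4\pi p_1+O(\eta\la).
\end{gather*}
The last identity holds because $v=p_1/z+O(\eta^2)$ on $\rho\le r\le2\rho$, and $\int\chi_{\zb}/z=-\pi$.

Now $\dot b_{jk}=\pp_z^j\pp_{\zb}^k(G_\tau*F)(0)$, and $F_2$ is supported in $B_{2\rho}$ with $\rho\lesssim\ve\sqrt\tau$. This gives \eqref{bjk}. Formula \eqref{bdot} follows from $\pp_z^L\pp_{\zb}^LG_\tau(0)=(4\pi\tau)^{-1}L!\,(-4\tau)^{-L}$.

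For the pointwise bounds, fix $(z,t)$ with $R/4\le r\le r_0$, so that $r\approx\sigma$. Let $t_1=\max(0,T-2\sigma^2)$ and write
\[
\tilde v(t)=e^{(t-t_1)\Delta}\tilde v(t_1)+\int_{t_1}^te^{(t-t')\Delta}F(t')\,dt'.
\]
For $t'\ge t_1$, the functions $F_1$ and $F_2$ are supported in $B_{r/2}$. So the integral is
\[
O\big(\la(t_1)(T-t_1)^{-1/2}+(T-t_1)\sigma^n\big).
\]
If $t_1=0$, then \eqref{data2} gives \eqref{far}. If in addition $r\le2R$, then $\tau\approx T$, and \eqref{data2} and \eqref{bjk} give $|v-\Pi|\lesssim\la/\sqrt\tau$.

Suppose now that $t_1>0$. The function $e^{(t-t_1)\Delta}\tilde v(t_1)$ is caloric. Its Taylor polynomial of parabolic degree $n$ at $(0,T)$ is $\Pi_1=\sum b_{jk}(t_1)H_{jk}$. Expand this function by Duhamel's formula on $[0,t_1]$, and denote by primes the quantities at time $t'\le t_1$.

Consider the cylinder $|z|^2\le\tau'/2$, $T-t\le\tau'/2$. There the derivatives of parabolic order $i$ of $e^{(t-t')\Delta}F(t')$ are $O(\la'\tau'^{-(3+i)/2})$. The polynomial $\Pi^\circ$ has no Taylor remainder, and $\tilde v(0)-\Pi^\circ$ is controlled by \eqref{data2}. The total Taylor remainder is therefore at most a constant times
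\[
\frac{\la(0)}{\sqrt T}\Big(\frac\sigma{\sqrt T}\Big)^{n+1}+\int_{2\sigma^2}^T\frac{\la'}{\tau'^{3/2}}\Big(\frac\sigma{\sqrt{\tau'}}\Big)^{n+1}d\tau'\ \lesssim\ \sigma^n|\log\sigma|^{-1-1/n}.
\]
Thus $|v-\Pi_1|\lesssim\sigma^n|\log\sigma|^{-1-1/n}$. Since $|\bZ(t_1)|\le1$, we have $|\Pi_1|\lesssim|\log T|^{-1/n}\sigma^n$, and \eqref{far} follows. If $r\le2R$, then $|\Pi-\Pi_1|\lesssim\la/\sqrt\tau$ by \eqref{bjk}.

So in all cases $|v-\Pi|\lesssim\la/\sqrt\tau$ for $R/4\le r\le2R$. In that region $(\pp_t-\Delta)(v-\Pi)=O(\la\tau^{-3/2})$, and $\nabla(v-\Pi)=O(\la/T)$ at $t=0$. The local gradient estimate for the heat equation completes the proof of \eqref{match}.
\end{proof}

\section{The inner problem}\label{s6}

\begin{lemma}\label{psi}
For a suitable $c_0$, we have $|\psi-\psi_0|_w\lesssim As^{-3/4}$ on $B_R$.
\end{lemma}

\begin{proof}
The bound holds at $t=0$ by \eqref{data3}. It holds on $r=R$ by \eqref{match}, because there $\ell=1+O(1/s)$ and $\Pi'_{\zb}=O(As^{-3/4})$.

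We next estimate $\cL\psi_0$, which vanishes for $r\le K\la$. Let $K\la\le r\le R$. The function $\ell$ is harmonic and $\ell_t=O(1/(s\tau))$. The function $H_{\zb}$ is caloric and radial, and $\dot bH_{\zb}=O(A/(s\tau))$. Hence
\[
|(\pp_t-\Delta)\psi_0|\lesssim\frac As\big(\tau^{-1}+\la^{-2}\mathbf 1_{r\le2K\la}\big).
\]
With $\Upsilon=As^{-1}\log(r/\la)$, we have
\[
|\psi_0|+r|\nabla\psi_0|\lesssim r+\Upsilon,\qquad r|\pp_z\psi_0|+r^2|\nabla\pp_z\psi_0|\lesssim\Upsilon .
\]
Recall that $w_z=v_z$ and $w_t=v_t$. By \eqref{der} and \eqref{crude}, the other terms of $\cL\psi_0$ are at most a constant times
\[
(\mu+r^2)\frac{\mu}{r^2}(r+\Upsilon)+(\mu+r^2)\frac\Upsilon r+\Upsilon .
\]
Here $r\mu\lesssim\tau^L\le A/s$ and $\mu\lesssim\la/r+\tau^{1/2}$. Also $\tau^{1/2}\le(\la/r)^\nu$ with $\nu=1/(2L)$. Altogether,
\begin{equation}\label{err}
\|\cL\psi_0\|\lesssim\frac As\big(\tau^{-1}+\la^\nu r^{-2-\nu}\mathbf 1_{r\ge K\la}\big).
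\end{equation}

By \eqref{crude}, $J\ge-C$ on $B_R$. On $K\la\le r\le2K\la$, we interpolate between $|w-h|\lesssim\ve$ and \eqref{der} to get $w_z=h'+o(1/\la)$. So $J\ge c\la^{-2}$ on this annulus, with $c$ depending only on $K$.

Choose a smooth function $g$ that is constant on $[0,K]$ and equals $-x^{-\nu}$ for $x\ge2K$. Put
\[
\Theta=As^{-3/4}\Big(C_1+g(r/\la)-\frac{r^2}{R^2}\Big).
\]
Take $C_1$ so large that $\Theta\ge As^{-3/4}$ on $B_R$, and that $J\Theta$ dominates $2As^{-3/4}(|\Delta g(r/\la)|+\la^{-2})$ on the annulus. For $r\ge2K\la$ we have $-\Delta g(r/\la)=\nu^2\la^\nu r^{-2-\nu}$.

Finally $|\Theta_t|\le CAs^{-3/4}/\tau$ with $C$ independent of $c_0$, while $-\Delta(-r^2/R^2)=4/(c_0^2\tau)$. For small $c_0$ we conclude that
\[
(\pp_t-a\Delta+aJ)\Theta\gtrsim As^{-3/4}\big(\tau^{-1}+\la^\nu r^{-2-\nu}\mathbf 1_{r\ge K\la}\big).
\]
By \eqref{kato}, \eqref{err} and the maximum principle, a fixed multiple of $\Theta$ bounds $\|\psi-\psi_0\|$.
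\end{proof}

\begin{lemma}\label{close}
We have $\mathcal E=o(1)$.
\end{lemma}

\begin{proof}
The third quantity in $\mathcal E$ is handled by Lemma \ref{psi}. For the other two, let $g=v-h$. On $\rho\le r\le R$ we have $|g_{\zb}|\lesssim A$, and on $r=R$ we have $|g|\lesssim A\sqrt\tau$ by \eqref{match}. The Cauchy--Pompeiu formula on this annulus gives
\begin{equation}\label{laurent}
g=g^-+O(A\sqrt\tau),\qquad|g^-|\lesssim\frac\rho r\sup_{|z|=\rho}|g|\qquad\text{for }2\rho\le r\le R/2,
\end{equation}
where $g^-$ is holomorphic in $r>\rho$ and vanishes at infinity.

By \eqref{small}, on the circle $r=3\rho$ we then have
\[
f=Q^2(w-h)\frac{1+|h|^2}{1+\bar hw}=Q^2g^-+O_*(\ve^2).
\]
On $B_{3\rho}$, equations \eqref{ric}, \eqref{crude} and \eqref{small} give
\begin{equation}\label{fbar}
\rho|f_{\zb}|\preceq\ve^2 .
\end{equation}

Apply the Cauchy--Pompeiu formula to $f$ on $B_{3\rho}$. Since $\deg Q^2=2m$, the Cauchy integral of $Q^2g^-$ is a polynomial $S\in\mathcal P$. Hence $f=S+O_*(\ve^2)$ on $B_{2\rho}$. Testing \eqref{orth} with this $S$ gives $\|S\|_\infty\preceq\ve^2$. Therefore $|\zeta|\preceq\ve^2$ on $B_{2\rho}$.

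In particular $|g|\preceq\ve^2$ on $r=\rho$. Now \eqref{laurent} gives $|\zeta|\preceq\ve^2$ on all of $B_{3\rho}$, and for large $N$ this is $o(\ve)$. It also gives $|g|\le o(1)\mu$ for $2\rho\le r\le R/2$. For $r\ge R/2$ we use \eqref{far} and $|h|\lesssim\sigma^n/s$.
\end{proof}

\section{The reduced equations}\label{s7}

\begin{lemma}\label{red}
The parameters satisfy
\begin{align}
\dot p_1&=-\frac{4b\tau^{L-1}}{ns}+O(s^{-3/4}\la/\tau),\label{r1}\\
d_j\dot p_j+p_j\omega_{j+1}&=8\beta\bar p_1\mathbf 1_{j=1}+O\big(\la_j\vartheta/(\tau s)\big),\label{r2}\\
4s\,\dot p_{j+1}+\tfrac12d_j^2\dot p_j+p_jd_j\omega_{j+1}&=O(s^{1/4}\la_{j+1}/\tau).\label{r3}
\end{align}
\end{lemma}

\begin{proof}
Fix $S\in\mathcal P$ with $\|S\|_\infty\preceq1/\rho$. Let $\tilde X=(1+|\zeta|^2)^2S/\tilde Q^2$. This is a smooth vector field along $u$, and $(X,\tilde X)_w=\tilde Q^2X\bar S|\Phi|^{-4}$ for every $X$. By \eqref{cx},
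\begin{equation}\label{test}
\int\tilde Q^2w_t\,\bar S\,|\Phi|^{-4}\chi=-4\int\big(\psi,D_{\zb}(a\chi\tilde X)\big)_w .
\end{equation}
On the left, insert \eqref{ric}. Then use the time derivative of \eqref{orth} to move $\pp_t$ from $f$ to $|\Phi|^{-4}\chi$. The left side becomes
\[
\pi\langle\dot h,S/Q^2\rangle+O_*\big(\ve\rho(1+\cV)/\tau\big).
\]

On the right, a direct computation gives
\[
D_{\zb}\frac S{\tilde Q^2}=-2\,\frac{\overline{\tilde P}\tilde P_{\zb}+\overline{\tilde Q}\tilde Q_{\zb}}{|\tilde\Phi|^2}\,\frac S{\tilde Q^2},\qquad\tilde\Phi_{\zb}=f_{\zb}\Xi+f\Xi_{\zb}=O_*(\ve/\rho).
\]
So $|D_{\zb}\tilde X|_w\preceq\ve\rho^{-1}(\rho^{-1}+|\nabla\zeta|)$. The energy bound gives $\int_{B_{2\rho}}|\nabla\zeta|\preceq\rho$. Moreover $|\psi|_w\lesssim\rho/\tau$ and $|a-1|+\rho|\nabla a|\lesssim\rho^2$. Up to $O_*(\ve\rho/\tau)$, only the term containing $\chi_z$ remains.

For large $N$ we obtain, for $X$ equal to any $X_j$ or $Y_j$,
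\begin{equation}\label{mod}
\langle\dot h,X\rangle=-\frac4\pi\int\frac{\psi\,\overline X}{(1+|h|^2)^2}\,\chi_z+O\big((1+\cV)\eta\la_m/\tau\big).
\end{equation}

On $\rho\le r\le2\rho$, Lemma \ref{psi} gives
\[
\psi=2\beta\zb-\frac{2b\tau^{L-1}\log(1/\eta)}{ns}+O(As^{-3/4}).
\]
There we also have $h=O(\eta)$, $X_1=z^{-1}(1+O(\eta))$ and $Y_1=p_1z^{-2}(1+O(\eta))$. Since $\int\chi_z/\zb=-\pi$ and $\int\chi_z=0$, the first term on the right of \eqref{mod} equals
\[
-\frac{8b\tau^{L-1}\log(1/\eta)}{ns}+O(As^{-3/4})\ \text{ for }X_1,\qquad 8\beta\bar p_1+O(A\eta)\ \text{ for }Y_1 .
\]
If $j\ge2$, then $m\ge2$ and $|\psi|\lesssim\rho$ on this annulus. By \eqref{sizes}, the same term is $O(\la_j)$ for $X_j$ and $O(\eta^2\la_j)$ for $Y_j$.

Now \eqref{coerc} gives $\cV\lesssim1+o(1)\cV$, so $\cV\lesssim1$. The three equations follow from Lemma \ref{metric}. For \eqref{r3} we use $2\log(1/\eta)=4s+O(\log s)$ when $m\ge2$.
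\end{proof}

\begin{proof}[Proof of Proposition \ref{apriori}]
By Lemma \ref{close} it suffices to show that $|\bZ|\lesssim s^{-1/4}$. We integrate backwards from $t^*$, where $\bZ=0$.

If $j+k<n$, then \eqref{bjk} gives $|b_{jk}|\lesssim\la\tau^{-(1+j+k)/2}$. If $j+k=n$ and $(j,k)\ne(L-1,L)$, the first term in \eqref{bjk} is absent, and we get the same bound. These components of $\bZ$ are therefore $O(s^{-1/4})$.

Next use $s$ as the time variable, and let $y=p_1\tau^{-L}-4b/(Lns)$. This function vanishes at $t^*$. By \eqref{r1} and \eqref{bdot},
\[
y_s=Ly+O(s^{-7/4-1/n}),\qquad b_s=-\frac b{ns}-\frac L4\,y+O(s^{-2-1/n}).
\]
The first equation gives $y=O(s^{-7/4-1/n})$. The second then gives $(s^{1/n}b)_s=O(s^{-7/4})$. With $\epsilon=s^{-3/4}$, we obtain
\[
b=b_*(1+O(\epsilon)),\qquad p_1=\la(1+O(\epsilon)),\qquad\dot p_1=-(L+O(\epsilon))\la/\tau .
\]
If $m=1$, then \eqref{r2} says that $\frac d{dt}(p_1d_1)=O(\la/(\tau s))$. So $d_1=O(1/s)$, and the proof is complete.

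Let $m\ge2$, and assume inductively that
\[
p_j=(\alpha_j+O(\epsilon))\la_j,\qquad\dot p_j=-(l_j\alpha_j+O(\epsilon))\frac{\la_j}\tau,\qquad\omega_j=\Omega_j+O(\epsilon).
\]
By \eqref{r2} and \eqref{consts},
\[
\frac d{dt}(p_jd_j)=-\bar p_1\mathbf 1_{j=1}-p_j\bar\omega_j+O(\la_j/s)=\frac d{dt}(\alpha_j\gamma_j\la_j\tau)+O(\epsilon\la_j).
\]
Integration gives $d_j=(\gamma_j+O(\epsilon))\tau$. The same equation then gives $\dot d_j=-\gamma_j+O(\epsilon)$, so $\omega_{j+1}=\Omega_{j+1}+O(\epsilon)$.

If $j<m$, insert these values in \eqref{r3} and use $\tau\la_j=s\la_{j+1}/\tau$. By \eqref{consts},
\[
\dot p_{j+1}=-\big(l_{j+1}\alpha_{j+1}+O(\epsilon)\big)\la_{j+1}/\tau .
\]
One more integration gives $p_{j+1}=(\alpha_{j+1}+O(\epsilon))\la_{j+1}$, which closes the induction. All remaining components of $\bZ$ are thus $O(s^{1/2}\epsilon)=O(s^{-1/4})$.
\end{proof}

\section{Final adjustment of the parameters}\label{s8}

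\begin{proof}[Proof of Theorem \ref{main}]
\emph{Step 1: the choice of $\mathbf a$.} For $|\mathbf a|\le2$, let $[0,t_{\mathbf a})\subset[0,T)$ be the maximal interval on which $u$ is classical, $\theta(t)$ continues as a solution of \eqref{orth}, and $\cM<3$. By continuous dependence and the implicit function theorem, the set $\{(\mathbf a,t):t<t_{\mathbf a}\}$ is relatively open. The functions $\bZ$ and $\cM$ are continuous on it.

If $t_{\mathbf a}<T$, then $\sup\cM=3$ on $[0,t_{\mathbf a})$. Indeed, $\mathcal E<3$ and \eqref{ext} show that $u(t)$ has small oscillation on all balls of some fixed radius. So no bubble forms at $t_{\mathbf a}$ and $u$ continues. By the implicit function theorem, $\theta$ continues as well.

Fix $T'\in(0,T)$. Let $t^*(\mathbf a)$ be the first time at which
\[
\max_{[0,t]}\cM+\frac t{4T}\ge1,
\]
or $T'$ if that is smaller or no such time exists. The left side is continuous and strictly increasing in $t$. Hence $t^*$ is continuous, and so is the map $\mathbf a\mapsto\bZ(t^*(\mathbf a))$.

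On $|\mathbf a|=2$ we have $t^*=0$, and this map equals $\mathbf a+o(1)$ by \eqref{data3}. By Brouwer's theorem it has a zero. At the zero we have $t^*>0$, since $\mathcal E(0)=o(1)$, and so $\cM\le1$ on $[0,t^*]$. Proposition \ref{apriori} improves this to $\cM\le\frac12$, which forces $t^*=T'$.

Let $T'\uparrow T$ and take a limit point of these zeros. For the limit we have $\cM\le\frac12$ on $[0,t_{\mathbf a})$, and therefore $t_{\mathbf a}=T$. The estimates of \S\S\ref{s5}--\ref{s6} used only $\cM\le1$, so they hold on all of $[0,T)$.

\emph{Step 2: the limit map.} By \eqref{ext} and \eqref{der}, $u(t)$ converges in $C^1$, locally away from the points $q_i$, to a map $u_*$. Near each point, the limit $v_*$ of $v$ satisfies $|v_*|+r|\nabla v_*|\lesssim r^n$. So $u_*$ is Lipschitz and $u_*(q_i)=u^\circ(q_i)$.

By \eqref{ext}, \eqref{far} and \eqref{der}, $u_*\to u^\flat$ in $H^1\cap L^\infty$ as $T\to0$. Hence $\|u_*-u^\circ\|_{H^1\cap L^\infty}<\delta$ for small $T$.

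\emph{Step 3: the bubbles.} Now fix $T$ and let $t\uparrow T$. On $B_\rho$ we have $u-\Sigma(h)\to0$ uniformly. The $L^2$ estimate for $\pp_{\zb}$ and \eqref{fbar} give $\|\nabla f\|_{L^2(B_\rho)}\preceq\ve$. So the gradient of $u-\Sigma(h)$ also tends to zero in $L^2(B_\rho)$.

For any fixed $r_1\le r_0$, estimate \eqref{der} controls $u$ on $\rho\le r\le r_1$. In the limit, $|u-\e|$ and the $L^2$ norm of $\nabla u$ are $O(r_1)$ there. It therefore remains only to decompose $\Sigma(h)$.

Let $\iota(w)=-1/w$, which is a rotation of the sphere. Consider the annulus $\eta^{1/2}\le r/\la_j\le\eta^{-1/2}$, extended to $r=0$ if $j=m$ and to $r=\infty$ if $j=1$. By \eqref{tails}, on this annulus the spherical distance from $h$ to $\iota^{j-1}(\alpha_j\la_j/z)$ tends to zero uniformly. Moreover
\[
\Sigma\big(\iota^{j-1}(\alpha_j\la_j/z)\big)=O^{(j)}\,W\Big(\frac z{|\alpha_j|\la_j}\Big),
\]
with $O^{(j)}\in SO(3)$, $O^{(1)}=I$ and $O^{(j)}\e=(-1)^{j-1}\e$. Because these limit values alternate, we get
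\[
\Sigma(h)-\e-\sum_{j=1}^mO^{(j)}\Big[W\Big(\frac z{|\alpha_j|\la_j}\Big)-\e\Big]\to0\qquad\text{uniformly on }\C.
\]

Since $h$ is holomorphic, the convergence is in $C^1$, after rescaling, on each annulus $\Lambda^{-1}\le r/\la_j\le\Lambda$ with $\Lambda$ fixed. As $\Lambda\to\infty$, these $m$ annuli capture the energy $8\pi m$, which is the total energy of $\Sigma(h)$. So the gradient of the left side tends to zero in $L^2$.

This proves \eqref{decomp}, with $O_{ij}=O_iO^{(j)}$ and $\kappa_{ij}=|\alpha_j|\kappa_i$. It also gives \eqref{defect} with the prescribed $m_i$, and hence the corollary.
\end{proof}

\end{document}
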